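# On the loss of uniqueness at blowup for a class of nonlinear wave equations with small initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small smooth solutions of $\partial_t^2u-\operatorname{div}(c^2(u)\nabla u)=0$, $c'(0)\ne0$, blow up in one and two space dimensions. We show that the entropy condition does not determine what happens next. In one dimension the equation is the $p$-system of isentropic gas dynamics. There, every datum of small total variation has a global bounded weak solution that conserves energy locally, and the bounded entropy solution is unique if and only if no shock forms. In two dimensions, for all nontrivial small radial data, uniqueness holds up to the lifespan and fails immediately afterwards, even among radial solutions that conserve energy. We assume one nondegeneracy condition on $c$, which holds for the pressure-gradient model and for polytropic gases with $\gamma\neq3$.

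**Keywords:** Nonlinear wave equation, $p$-system, lifespan, entropy solution, non-uniqueness, convex integration.

**2020 Mathematics Subject Classification:** 35L65, 35L72, 35A02.

## §1. Introduction and main results

The subject of this paper is the continuation past blowup of solutions to
$$\partial_t^2u-\operatorname{div}(c^2(u)\nabla u)=0,\qquad x\in\mathbb R^n,\quad n=1,2,\tag{1.1}$$
where $c$ is smooth and
$$c(u)=1+u+O(u^2),\qquad c''(0)\neq\tfrac32 .\tag{1.2}$$
Any $c$ with $c(0)>0$ and $c'(0)\ne0$ can be scaled so that $c(0)=c'(0)=1$. Put $P(u)=\int_0^uc^2$ and $Q(u)=\int_0^uP$. The first-order form of (1.1), for $U=(u,v)$, is
$$\partial_tu+\operatorname{div}v=0,\qquad \partial_tv+\nabla P(u)=0.\tag{1.3}$$
The energy $\mathcal E(U)=\frac12|v|^2+Q(u)$ is strictly convex, and the entropy condition is
$$\partial_t\mathcal E(U)+\operatorname{div}(P(u)v)\le0.\tag{1.4}$$

An *entropy solution* on $[0,T)$ is a bounded $U\in C([0,T);L^1_{\rm loc})$ that satisfies (1.3)–(1.4) in distributions, with $u$ ranging in a compact interval about $0$ on which $c,c'>0$. It is *conservative* if equality holds in (1.4).

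Two models lead to (1.1). The pressure-gradient equation corresponds, after scaling, to $c=e^u$. For $n=1$, (1.3) describes an isentropic gas in Lagrangian coordinates. A polytropic gas has $c''(0)=(\gamma+3)/(\gamma+1)$ after scaling, so that (1.2) means $\gamma\ne3$.

The breakdown of smooth solutions is well understood. For $n=2$ and nontrivial radial data $(u,\partial_tu)|_{t=0}=(\varepsilon u_0,\varepsilon u_1)$ in $C_0^\infty$, Li, Witt and Yin [20] proved that the lifespan satisfies
$$\lim_{\varepsilon\to0}\varepsilon\sqrt{T_\varepsilon}=\tau_0=-\frac1{2\min F_0'},\tag{1.5}$$
where $F_0$ is the Friedlander radiation field. Nondegenerate non-radial data were treated in [14]. One expects a dissipating shock after $T_\varepsilon$, as constructed for spherical Euler flows in [24]. By contrast, the one-dimensional variational wave equation has global conservative solutions [5].

Entropy solutions are unique while a Lipschitz solution exists [10], [15]. For $n=1$, data of small variation have global entropy solutions [16]. These are unique among solutions of small variation [3], [4], and among bounded entropy solutions with strong traces [6]. Whether boundedness alone suffices is a classical question.

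For the multidimensional Euler equations it does not suffice [13], even for Lipschitz data [8], planar shocks [19], or certain smooth data [9]. Those constructions use oscillating vorticity, which (1.3) cannot create. In one dimension, non-unique continuous weak solutions of certain systems were obtained in [7], without an entropy condition. Kirchheim, Müller and Šverák [18] proposed studying the $p$-system with its energy as a differential inclusion. That inclusion contains no $T_4$ or $T_5$ configuration [21], [17], the usual starting points of convex integration.

Our results are the following.

**Theorem 1.1.** *Let $n=1$ and assume (1.2). There is $\varepsilon_0>0$ such that the following holds for every datum with $\|U_0\|_{L^\infty}+\operatorname{TV}(U_0)\le\varepsilon_0$.*

(i) *There is a conservative solution on $[0,\infty)$.*

(ii) *For each $0<T\le\infty$, exactly one of the following occurs:*

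&nbsp;&nbsp;(a) *there is only one entropy solution on $[0,T)$, and it is locally Lipschitz for $0<t<T$;*

&nbsp;&nbsp;(b) *there are infinitely many global conservative solutions that are pairwise different on $[0,T)$.*

**Theorem 1.2.** *Let $n=2$ and assume (1.2). Let $u_0,u_1\in C_0^\infty(\mathbb R^2)$ be radial and not both zero. Take*
$$U|_{t=0}=\Big(\varepsilon u_0,\ -\varepsilon x\int_0^1u_1(sx)\,s\,ds\Big),$$
*so that $\partial_tu|_{t=0}=\varepsilon u_1$. There is $h>0$, depending only on $c$, such that for all small $\varepsilon$:*

(i) *every entropy solution equals the smooth solution for $t<T_\varepsilon$;*

(ii) *for each $T\in(T_\varepsilon,(1+h)T_\varepsilon]$, there are infinitely many radial conservative solutions on $[0,(1+h)T_\varepsilon)$ that are pairwise different on $[0,T)$.*

**Remark 1.1.** Case (b) occurs whenever Glimm's solution has a shock before time $T$. This includes a single weak shock, for every $T>0$, and smooth data, for every $T$ beyond the lifespan. In two dimensions, (1.5) is also the formula for the time at which uniqueness is lost.

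**Remark 1.2.** Lemma 3.2 shows that the set studied in [18], [21], [17] has a nontrivial rank-one convex hull. Proposition 3.5 shows that uniformly small conservative solutions can converge weakly to a function that does not solve (1.3).

**Remark 1.3.** Admissibility here means the physical condition (1.4). We make no claim about vanishing viscosity limits, or about solutions required to satisfy the inequalities for all convex entropies. The case $c''(0)=\frac32$ and non-radial data are not covered.

The idea of the proof is to store the energy lost at shocks in sound waves of very short wavelength. On average, such waves behave like heat. We therefore add a thermal energy to (1.3) and solve the resulting $3\times3$ system, with no heat initially. Convex integration then replaces the heat by actual oscillations.

A square wave of amplitude $\delta$ carries energy of order $\delta^2$, but violates the energy balance only at order $\delta^3$. Finer waves running in both directions absorb this violation. One more error of order $\delta^3$ remains, and it is removed by making the square wave asymmetric. This is where $c''(0)\ne\frac32$ enters. The general framework of subsolutions and in-approximations comes from [13] and [22], following Gromov.

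The subsolution is built in §2 and converted into conservative solutions in §3. In §4 we show that heat is produced as soon as Lipschitz regularity is lost, and we prove the theorems. Quoted results are collected in the appendix.

We use these conventions:

- $|U|=|u|+|v|$.
- For a quantity with two values $f_\pm$, we write $[f]=f_+-f_-$ and $\bar f=\frac12(f_++f_-)$.
- A $BV$ function has *no jumps* if its derivative has no jump part. The ordinary chain rule then applies, and the function is continuous in $x$ for almost every $t$ [1, §§3.10–3.11].

## §2. Construction of a subsolution

Let $\beta\in C_0^\infty(\mathbb R)$. We treat both theorems through the system
$$u_t+v_x+\beta v=0,\qquad v_t+P(u)_x=0,\qquad \mathcal E(U)_t+(P(u)v)_x+\beta P(u)v=0.\tag{2.1}$$
Its solutions are conservative solutions for $n=1$ if $\beta=0$, and radial conservative solutions for $n=2$ wherever $\beta=1/x$.

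For $z=(u,v,q,E,J)\in\mathbb R^5$, consider the linear system
$$u_t+v_x+\beta v=0,\qquad v_t+q_x=0,\qquad E_t+J_x+\beta J=0.\tag{2.2}$$
Then (2.1) says that $G(U)=(u,v,P(u),\mathcal E(U),P(u)v)$ solves (2.2). Set
$$\kappa=\frac{2P'}{P''},\qquad \Gamma=\frac{5(P'')^2-4P'P'''}{12P''}.$$
By (1.2), $\Gamma(0)=(3-2c''(0))/6\neq0$. Fix a small $r_0>0$, depending only on $c$, such that $P'>0$, $P''>0$ and $\Gamma\ne0$ for $|u|\le3r_0$. Let $K=\{G(U):|U|\le2r_0\}$.

We measure the deviation of $z$ from $G(U)$ by
$$R=q-P(u),\qquad j=J-qv,\qquad d=E-\mathcal E(U)-\kappa(u)R.\tag{2.3}$$
For $0<\delta\le\delta_0$, where $\delta_0<r_0^2$ will be fixed in Lemma 3.2, define the open sets
$$\mathcal V_\delta=\big\{z:\ |U|<2r_0-\sqrt\delta,\quad |R-\delta^2|<\delta^{5/2},\quad |j|<\delta^{5/2},\quad |d|<\delta^3\big\}.$$
The plane waves of (2.2) with $\beta=0$ and speed $\lambda$ have amplitudes in
$$\Lambda=\{(a,\lambda a,\lambda^2a,e,\lambda e):\ a,e,\lambda\in\mathbb R\}.$$
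We say that $z$ *splits* into $z_\pm$ if $z$ lies on the segment $[z_-,z_+]$ and $z_+-z_-\in\Lambda$.

Let $\mathcal U_0=\bigcup_{\delta\le\delta_0}\mathcal V_\delta$. Let $\mathcal U_{i+1}$ consist of the points that split into two points of $\mathcal U_i$, and put $\mathcal U=\bigcup_i\mathcal U_i$. Since segments can be translated, $\mathcal U$ is open. It is bounded, and $|U|<2r_0$ on it.

A *subsolution* on $[0,T)$ is a bounded weak solution $z\in C([0,T);L^1_{\rm loc})$ of (2.2) with three properties:

- $z(0,x)\in K$ for almost every $x$;
- for every $t\in(0,T)$ and almost every $x$, $z$ is jointly continuous at $(t,x)$;
- $z\in K\cup\mathcal U$ at every point of continuity.

**Lemma 2.1.** *There are $\varepsilon_0,h_0>0$, with $h_0=\infty$ if $\beta=0$, such that for $\|U_0\|_{L^\infty}+\operatorname{TV}(U_0)\le\varepsilon_0$ there is a subsolution $z\in BV_{\rm loc}$ on $[0,h_0)$ with $z(0)=G(U_0)$. On any open set where $R=0$ almost everywhere, its component $U$ solves (2.1) and has no jumps.*

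**Proof.** Close (2.2) by requiring $j=d=0$. Put
$$\Theta(u)=\exp\int_0^u\frac{du'}{\kappa(u')},\qquad S=\frac{\kappa R}{\Theta},\qquad e(u,S)=Q(u)+\Theta(u)S.$$
The closure then reads
$$E=\tfrac12v^2+e(u,S),\qquad q=e_u(u,S),\qquad J=qv .$$
Thus (2.2) becomes the system of non-isentropic Lagrangian gas dynamics for $(u,v,E)$, with specific volume $1-u$, entropy $S$ and temperature $\Theta$. Its characteristic speeds are $0$ and $\pm\sqrt{e_{uu}}$. Near the origin, $e_{uu}>0$ and $e_{uuu}>0$. Hence the middle field is linearly degenerate and the other two are genuinely nonlinear.

Lemma A.1 gives a solution with datum $(U_0,\mathcal E(U_0))$ that has the required continuity and satisfies $|U|<r_0$, $|R|<\delta_0^2$.

We claim that $S_t\ge0$. Off the jump set, the chain rule and (2.2) give
$$\Theta S_t=E_t-vv_t-qu_t=0.$$
Stationary jumps do not contribute to $S_t$. At a moving jump, let $+$ denote the later state. The Rankine–Hugoniot relations give $[e]=\bar q\,[u]$, and Taylor expansion yields
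$$\bar\Theta\,[S]=\tfrac1{12}e_{uuu}[u]^3+O([u]^4).$$
Lax's condition means $[u]>0$. Hence $[S]>0$, which proves the claim.

Since $S(0)=0$, we have $R\ge0$. Where $R=0$, we have $z\in K$. Where $R>0$, we have $z\in\mathcal V_{\sqrt R}$. So $z$ is a subsolution.

If $R=0$ on an open set, that set contains no moving jumps. It contains no stationary jumps either, because these satisfy $[v]=[P(u)]=0$. ∎

## §3. From subsolutions to conservative solutions

### Part 1. Reduction of the scale $\delta$

**Lemma 3.1.** *Let $|U|\le2r_0$, $|R|\le C_0\delta^2$, $C_0^{-1}\delta^2\le\mu_2\le C_0\delta^2$, $|\mu_3|\le C_0\delta^3$ and $\sigma\in\{1,-1\}$. For small $\delta$, the point $z$ splits into $z_\pm$ with $U_\pm=U+O(\delta)$ and*
$$\begin{aligned}
R_\pm&=R-\tfrac12P''(u)\mu_2+O(\delta^3),\\
j_\pm&=j-\sigma c^3(u)\mu_2+O(\delta^3),\\
d_\pm&=d-\Gamma(u)\mu_3+O(\delta^4).
\end{aligned}\tag{3.1}$$
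*The constants depend only on $c$ and $C_0$.*

**Proof.** Let $a_-<0<a_+$ be the roots of $a^2-(\mu_3/\mu_2)a-\mu_2=0$. They are $O(\delta)$. Let $\langle\cdot\rangle$ be the weighted mean over $\pm$ for which $\langle a\rangle=0$. The quadratic equation gives $\langle a^2\rangle=\mu_2$ and $\langle a^3\rangle=\mu_3$. Put
$$u_\pm=u+a_\pm,\qquad \lambda=\sigma\sqrt{[P]/[u]},\qquad z_\pm=z+a_\pm(1,\lambda,\lambda^2,e,\lambda e),$$
and choose $e$ so that $d_+=d_-$. Then $z$ splits into $z_\pm$.

Since $[q]=[P]$, the values $R_\pm$ coincide. Their common value is
$$R'=R+P(u)-\langle P\rangle=R-\tfrac12P''\mu_2-\tfrac16P'''\mu_3+O(\delta^4).\tag{3.2}$$

Next, $\langle j\rangle=J-\langle qv\rangle=j-\lambda^3\mu_2$. From $[d]=0$ we get $[E]=\bar v[v]+[Q]+R'[\kappa]$. Therefore
$$[j]=\lambda[E]-\bar q[v]-\bar v[q]=\lambda\big([Q]-\bar P[u]+R'([\kappa]-[u])\big)=O(\delta^3),$$
where the trapezoidal rule was used for $[Q]-\bar P[u]$. This proves the second line of (3.1).

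Finally,
$$d_\pm=\langle d\rangle=d+\kappa(u)R-\langle\kappa\rangle R'-\tfrac12\lambda^2\mu_2-\big(\langle Q\rangle-Q(u)\big).$$
We have $\langle\kappa\rangle=\kappa(u)+O(\delta^2)$. Since $a_++a_-=\mu_3/\mu_2$, we also have
$$\lambda^2\mu_2=P'\mu_2+\tfrac12P''\mu_3+O(\delta^4),\qquad \langle Q\rangle-Q(u)=\tfrac12P'\mu_2+\tfrac16P''\mu_3+O(\delta^4).$$
With (3.2), this gives
$$d_\pm=d+\big(\tfrac12\kappa P''-P'\big)\mu_2+\big(\tfrac16\kappa P'''-\tfrac5{12}P''\big)\mu_3+O(\delta^4).$$
The first bracket vanishes and the second equals $-\Gamma$. ∎

**Lemma 3.2.** *If $\delta_0$ is small, every $z\in\mathcal V_\delta$ splits into two points, each of which splits into two points of $\mathcal V_{\delta/2}$.*

**Proof.** Define $\mu',\mu''$ by
$$\tfrac12P''(u)(\mu'+\mu'')=R-\tfrac14\delta^2,\qquad c^3(u)(\mu'-\mu'')=j.$$
Both numbers are comparable to $\delta^2$. Apply Lemma 3.1 with $(\sigma,\mu_2,\mu_3)=(1,\mu',d/\Gamma(u))$. Then apply it to each resulting point with $(-1,\mu'',0)$.

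The first splitting changes the coefficients in (3.1) by $O(\delta)$. Hence the four final points satisfy
$$R=\tfrac14\delta^2+O(\delta^3),\qquad j=O(\delta^3),\qquad d=O(\delta^4).$$
The total change of $U$ is $O(\delta)$, which is less than $\sqrt\delta-\sqrt{\delta/2}$. So the four points lie in $\mathcal V_{\delta/2}$. ∎

### Part 2. The iteration

For smooth functions $\chi,\psi$ of $(t,x)$, the field
$$L_\beta(\chi,\psi)=(\chi_{xx}+\beta\chi_x,\ -\chi_{tx},\ \chi_{tt},\ \psi_x+\beta\psi,\ -\psi_t)$$
solves (2.2). Fix an open unit square $\Sigma$ in the $(t,x)$-plane, with a vertex at the origin and sides of irrational slope. A *pattern* is a field $\zeta=L_0(\chi,\psi)$ with $\chi,\psi\in C_0^\infty(\Sigma)$. Patterns have mean zero. They can be transferred to smaller parallel squares by rescaling $\chi$ and $\psi$.

**Lemma 3.3.** *For $z\in\mathcal U$ and $\nu>0$, there is a pattern $\zeta$ such that $z+\zeta\in\mathcal U$ everywhere and $\int_\Sigma\operatorname{dist}(z+\zeta,K)<\nu$.*

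**Proof.** Let $I(z)$ be the infimum of this integral over all patterns with $z+\zeta\in\mathcal U$. We first show that
$$I(z)\le\max\{I(z_+),I(z_-)\}\quad\text{if $z$ splits into }z_\pm\in\mathcal U.\tag{3.3}$$

We may write $z=\theta z_++(1-\theta)z_-$ with $0<\theta<1$ and $[z]=(a,\lambda a,\lambda^2a,e,\lambda e)$. Choose a smooth periodic $f$ such that $f''$ takes values in $[-\theta,1-\theta]$ and equals an endpoint on intervals filling most of a period. Choose a cutoff $\phi\in C_0^\infty(\Sigma;[0,1])$ equal to $1$ on most of $\Sigma$. Set
$$\chi=aN^{-2}\phi\, f(N(x-\lambda t)),\qquad \psi=eN^{-1}\phi\, f'(N(x-\lambda t)).$$
Then $L_0(\chi,\psi)=\phi f''[z]+O(N^{-1})$, and the error vanishes where $\phi$ is locally constant.

For large $N$, the field $z+L_0(\chi,\psi)$ takes values in $\mathcal U$. It equals $z_+$ or $z_-$ on open sets of measure as close to $1$ as we please. Fill most of these sets with finitely many disjoint small squares, and insert nearly optimal patterns for $z_\pm$. As $\mathcal U$ is bounded, (3.3) follows.

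By Lemma 3.2 and (3.3), for every $i$,
$$\sup_{\mathcal V_\delta}I\le\sup_{\mathcal V_{2^{-i}\delta}}I\le\sup_{\mathcal V_{2^{-i}\delta}}\operatorname{dist}(\cdot,K)\le C4^{-i}.$$
Thus $I=0$ on $\mathcal U_0$. By (3.3) and induction, $I=0$ on $\mathcal U$. ∎

**Lemma 3.4.** *Let $z$ be a subsolution on $[0,T)$, and let $T'<T$ and $L,\nu>0$. There are subsolutions $z^N$, with $z^N-z\in C_0^\infty((0,T)\times\mathbb R)$, such that $z^N(t)-z(t)\to0$ weakly\* in $L^\infty(\mathbb R)$, uniformly in $t$, and*
$$\limsup_{N\to\infty}\ \sup_{t\le T'}\int_{-L}^L\operatorname{dist}(z^N,K)\,dx\le C(1+L)\nu .\tag{3.4}$$

**Proof.** To each point of continuity $p$ we attach a pattern $\zeta_p$ and an open neighborhood $O_p\subset(0,T)\times\mathbb R$ on which $|z-z(p)|<\nu$. If $z(p)\in K$, take $\zeta_p=0$. Otherwise take $\zeta_p$ from Lemma 3.3, and shrink $O_p$ so that $z(O_p)+\zeta_p(\Sigma)$ lies in a compact subset of $\mathcal U$.

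The open set $O=\bigcup_pO_p$ has full measure on each time slice with $0<t<T$. Choose $t_0>0$ such that $\int_{-L}^L\operatorname{dist}(z,K)\,dx<\nu$ for $t\le t_0$.

For each $t\in[t_0,T']$, there is a compact $A\subset[-L,L]$ of measure greater than $2L-\nu$ with $\{t\}\times A\subset O$. The same $A$ works for nearby times. By compactness of $[t_0,T']$, there is thus a compact set $A^*\subset O$ whose slices, for $t_0\le t\le T'$, omit less than $\nu$ of $[-L,L]$.

Tile the plane by translates of $m^{-1}\Sigma$. For large $m$, each of the finitely many cells meeting $A^*$ lies in some $O_p$. Write $\zeta_p=L_0(\chi_p,\psi_p)$ and extend $\chi_p,\psi_p$ periodically. For $N$ a multiple of $m$, add to $z$ on that cell the field
$$L_\beta\big(N^{-2}\chi_p(N\cdot),\,N^{-1}\psi_p(N\cdot)\big)=\zeta_p(N\cdot)+O(N^{-1}).$$
This field vanishes near the boundary of the cell. For large $N$, the result $z^N$ is a subsolution.

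Lemma A.4, applied to $\zeta_p$, gives the weak convergence. Applied to $\operatorname{dist}(z(p)+\zeta_p,K)$, it shows that the selected cells contribute at most $4L\nu$ to (3.4). The rest of each slice contributes at most $C\nu$. ∎

**Proposition 3.5.** *Let $z$ be a subsolution on $[0,T)$ with $z(0)=G(U_0)$. There are weak solutions $U^{(m)}\in C([0,T);L^1_{\rm loc})$ of (2.1) with datum $U_0$ such that $|U^{(m)}|\le2r_0$ and $G(U^{(m)})\to z$ weakly\*. They have infinitely many different restrictions to any set of positive measure on which $z\notin K$.*

**Proof.** Take finite $T_i\uparrow T$ and $L_i\uparrow\infty$. Starting from $z_0=z$, Lemma 3.4 gives subsolutions $z_i$, $i\ge1$, with the same datum and with
$$\sup_{t\le T_i}\int_{-L_i}^{L_i}|z_i-G(U_i)|\,dx\le4^{-i}.\tag{3.5}$$
Here we used $|z-G(U)|\le C\operatorname{dist}(z,K)$.

The family $\{\nabla\mathcal E(U_i(t)):t\le T_i\}$ is compact in $L^1(-L_i,L_i)$. By taking $N$ large when constructing $z_{i+1}$, we can therefore also arrange that
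$$\sup_{t\le T_i}\Big|\int_{-L_i}^{L_i}\big(E_{i+1}-E_i-\nabla\mathcal E(U_i)\cdot(U_{i+1}-U_i)\big)\,dx\Big|\le4^{-i}.$$
By (3.5) and the uniform convexity of $\mathcal E$,
$$\sup_{t\le T_i}\int_{-L_i}^{L_i}|U_{i+1}-U_i|^2\,dx\le C4^{-i},\qquad i\ge1.$$
Hence $U_i$ converges in $C([0,T);L^2_{\rm loc})$ to some $U^*$, and $z_i\to G(U^*)$ in $L^1_{\rm loc}$. So $U^*$ solves (2.1) with datum $U_0$.

The weak\* topology is metrizable on bounded sets. In such a metric we can make the distance from $z_i$ to $z_{i+1}$ less than $2^{-i}/m$ for every $i\ge0$. Call the resulting solution $U^{(m)}$. Then $G(U^{(m)})\to z$ weakly\*.

If the $U^{(m)}$ had only finitely many restrictions to some set, a subsequence would be constant there. This would force $z\in K$ almost everywhere on that set. ∎

## §4. The time at which uniqueness is lost

It remains to show that the subsolution of Lemma 2.1 leaves $K$ once the gradient blows up. Introduce the Riemann invariants
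$$y=v+\int_0^uc,\qquad w=v-\int_0^uc.$$
The next lemma is in the spirit of Dafermos's work on continuous solutions [11]. Its proof uses families of entropies like those of [23].

**Lemma 4.1.** *Let $r_0$ be small. Let $U$ be a $BV_{\rm loc}$ solution of (2.1) on $(t_1,t_2)\times(x_1,x_2)$, continuous in $t$ with values in $L^1_{\rm loc}$, with $|U|\le2r_0$ and no jumps. For each $h>0$ there is $N=N(h,c,\beta)$ such that, for $x_1+h<x<x_2-h$,*
$$y_x,\,w_x\ge-2N\quad\text{if }t<t_2-h,\qquad y_x,\,w_x\le2N\quad\text{if }t>t_1+h .$$

**Proof.** The reflections $(x,v)\mapsto(-x,-v)$ and $(t,x)\mapsto(-t,-x)$ preserve the form of (2.1). So it suffices to bound $y_x$ from below. Regard $c$ and $s=-cv$ as functions of $(y,w)$. Then $c_y>0$, and the chain rule gives
$$y_t+cy_x=\beta s,\qquad w_t-cw_x=-\beta s.\tag{4.1}$$

**(A) Two families of entropies.** An entropy pair $(\eta,\varphi)$ is a solution of $\varphi_y=c\eta_y$, $\varphi_w=-c\eta_w$. For any smooth $\sigma(y,w)$, there are such pairs, depending smoothly on a parameter $k$, with
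$$c\eta-\varphi=\sigma\quad\text{on }y=k.$$
To obtain them, solve the linear Goursat problem
$$2c\eta_{yw}+c_w\eta_y+c_y\eta_w=0,$$
with $\eta=1$ on $w=0$ and $2c\eta_w+c_w\eta=\sigma_w$ on $y=k$. Then adjust the additive constant in $\varphi$.

Let $(\eta,\varphi)(k,y,w)$ correspond to $\sigma=0$, and $(\tilde\eta,\tilde\varphi)$ to $\sigma=s$. Put $\lambda=\varphi/\eta$. On $y=k$ we have $\lambda=c$ and $\lambda_y=0$, hence $\lambda_k=c_y$. Therefore, on some cube $|k|,|y|,|w|\le r_1$,
$$\tfrac12\le\eta\le2,\qquad\lambda_k\ge\theta>0.\tag{4.2}$$
We take $r_0$ so small that $|y|,|w|\le r_1/4$.

For a Lipschitz function $k(t,x)$, write $\eta^k=\eta(k,y,w)$, and define $\varphi^k,\lambda^k$ likewise. By (4.1), $\partial_t\eta^k+\partial_x\varphi^k$ is bounded. Hence, for Lipschitz curves $a(t),b(t)$,
$$\frac d{dt}\int_a^b\eta^k\,dx=\eta^k(\dot b-\lambda^k)\big|_{x=b}-\eta^k(\dot a-\lambda^k)\big|_{x=a}+O(|b-a|).\tag{4.3}$$
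A *$k$-curve* is a solution of $\dot x=\lambda^k$. Since $U(t,\cdot)$ is continuous for almost every $t$, the traces in (4.3) are defined, and $k$-curves exist by Carathéodory's theorem.

**(B) Barriers.** Suppose that the lower bound fails. Then there are a time $t_0$ at which $U(t_0,\cdot)$ is continuous and points $x_*\pm\ell$ with
$$y(t_0,x_*-\ell)-y(t_0,x_*+\ell)=4\Delta,\qquad \Delta\ge N\ell .$$
By bisection we may take $\ell$, and thus $\Delta$, arbitrarily small. Let $k_*$ be the mean of these two values of $y$.

We work on $[t_0,t_0+h']$, where $h'\le h/10$ is small and independent of $N$. Let $(X,k_0)(t)$ be a solution of
$$\dot X=\lambda,\qquad \dot k_0=\beta(X)(\lambda\tilde\eta-\tilde\varphi),\qquad (X,k_0)(t_0)=(x_*,k_*),$$
with the right sides evaluated at $(k_0,y(t,X),w(t,X))$. In the tube $|x-X(t)|\le\Delta$, define
$$k(t,x)=k_0(t)+\beta(X)\int_{X}^x\tilde\eta(k_0,y,w)\,dx' .$$
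Then $X$ is a $k$-curve and $k_x=\beta(X)\tilde\eta$. The balance law for $\tilde\eta$ and the equation for $k_0$ give $k_t=-\beta(X)\tilde\varphi+O(\Delta)$. So $k$ is uniformly Lipschitz, and
$$k_t+ck_x=\beta s+O(|y-k|+\Delta).$$

Put $k^\pm=k\pm\Delta e^{-A(t-t_0)}$. For a large constant $A$ and $h'\le1/A$, (4.1) gives
$$\pm(\partial_t+c\partial_x)(y-k^\pm)\ge0\quad\text{where }|y-k^\pm|<\Delta.\tag{4.4}$$

**(C) Invariant strips.** If $N$ is large, then at time $t_0$ we have $y>k^+$ on a short closed interval about $x_*-\ell$, and $y<k^-$ on one about $x_*+\ell$. Let $D^\pm$ be the strips bounded by $k^\pm$-curves issuing from the ends of these intervals.

Apply (4.3), with the function $k$, between $X$ and any one of these four curves. It shows that the curve stays within $C(\ell+h'\Delta)<\Delta$ of $X$. Applied with $k^\pm$ between the two edges of $D^\pm$, (4.3) shows that each strip keeps a positive width.

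Let $g=y-k^+$ and $0<\nu<\Delta$. Let $H_\nu$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\nu,\infty)$, with $|H_\nu'|\le2/\nu$. Since $\varphi^{k^+}-c\eta^{k^+}=O(g)$, the chain rule and (4.4) give
$$\partial_t\big(\eta^{k^+}H_\nu(g)\big)+\partial_x\big(\varphi^{k^+}H_\nu(g)\big)\le CH_\nu(g)+C\,1_{\{0<g<\nu\}}|g_x| .$$
The mass of the last measure tends to zero with $\nu$.

Integrate across $D^+$, whose edges carry no flux, and let $\nu\to0$. Gronwall's inequality gives $y>k^+$ almost everywhere in $D^+$. In the same way, $y<k^-$ almost everywhere in $D^-$. As $k^+>k^-$, the strips cannot overlap.

**(D) The strips overlap.** Let $a$ be the right edge of $D^+$ and $b$ the left edge of $D^-$. Put $M=\int_a^b\eta^{k^+}dx$. By (4.2) and (4.3),
$$M(t_0)\le\frac{4\Delta}N,\qquad \dot M\le-\frac{\theta\Delta}3+C|M| .$$
If $N$ is large in terms of $h'$, then $M$ changes sign before $t_0+h'$. The strips then overlap, contradicting (C). ∎

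**Proof of Theorem 1.1.** Take $\beta=0$, and let $z$ be the global subsolution of Lemma 2.1. Proposition 3.5 gives (i).

If $R>0$ on a set of positive measure in $\{t<T\}$, the same proposition gives (b).

Otherwise the component $U$ of $z$ solves (2.1) for $t<T$ and has no jumps. By Lemma 4.1, it is locally Lipschitz for $0<t<T$. Moreover, $u_t=-\frac12(y_x+w_x)$ is bounded above on $(0,T')\times\mathbb R$ for each $T'<T$. Lemma A.2 now gives (a). The two cases clearly exclude each other. ∎

**Proof of Theorem 1.2.** Part (i) follows from Lemma A.2.

For (ii), fix $\beta\in C_0^\infty(\mathbb R)$ equal to $1/r$ on $[0.2,4]$. Let $h_0\le1/20$ be as in Lemma 2.1, and put $h=h_0/2$. Choose $b<\tau_0$ with $b^2(1+h_0)>\tau_0^2(1+h)$, and set $t_1=b^2\varepsilon^{-2}-1$. By (1.5), for small $\varepsilon$,
$$t_1<T_\varepsilon<(1+h)T_\varepsilon<(1+h_0)t_1.$$
Rescale $(t,x)$ by the factor $t_1$. This leaves (1.3)–(1.4) unchanged and turns $t_1$ into $1$. We keep the symbols $T_\varepsilon$ and $T$ for the rescaled times.

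**(A) The solution at $t=1$.** Lemma A.3 gives
$$\int_0^\infty(|u_t|+|u_r|)\,dr+\|u\|_{C^3(|x|\le0.9)}+\|u_t\|_{C^2(|x|\le0.9)}\le C_b\,\varepsilon^{3/2}.\tag{4.5}$$
The radial component of $v$, also denoted $v$, equals $-r^{-1}\int_0^ru_t\,r'dr'$. By Fubini's theorem, $\int_0^\infty|v|r^{-1}dr\le\int_0^\infty|u_t|\,dr$. Since $v_r=-u_t-v/r$, the supremum and the variation of $U(1,\cdot)$ are $O(\varepsilon^{3/2})$.

Extend $U(1,\cdot)$ to $r<0$ by its value at $0$. Lemma 2.1 and Proposition 3.5 provide a subsolution $z$ and solutions $U^{(m)}$ of (2.1) on $[1,1+h_0)$ with this datum.

**(B) Gluing.** Multiply $(u,u_t)(1,\cdot)$ by a radial cutoff that equals $1$ for $r\le0.8$ and vanishes for $r\ge0.9$. By (4.5) and local well-posedness of (1.1) in $H^3\times H^2$, we obtain a small smooth radial solution $U^{\rm in}$ of (1.3) for $1\le t\le2$. Its datum agrees with $U(1,\cdot)$ for $r\le0.8$. For $r\ge2$, $U(1,\cdot)$ agrees with a stationary solution $U^{\rm out}=(0,\text{const}\cdot x/r^2)$.

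On $0.2<r<4$, each $U^{(m)}$ is a radial conservative solution of (1.3). By Lemma A.2, it equals $U^{\rm in}$ for $0.4\le r\le0.6$ and $U^{\rm out}$ for $2.5\le r\le3.5$.

Replace $U^{(m)}$ by $U^{\rm in}$ for $r<0.4$ and by $U^{\rm out}$ for $r>3.5$, and use the smooth solution for $t\le1$. This produces radial conservative solutions on $[0,1+h_0)\times\mathbb R^2$ with the prescribed data.

**(C) Non-uniqueness.** By (i), all these solutions equal the smooth one for $t<T_\varepsilon$. Passing to the weak limit, so does the component $U$ of $z$ on $(1,T_\varepsilon)\times(0.4,3.5)$.

Suppose that $R=0$ almost everywhere on $(1,T)\times(0.4,3.5)$. Since $T>T_\varepsilon$, Lemmas 2.1 and 4.1 bound the gradient of the smooth solution on $0.5\le r\le3$ as $t\uparrow T_\varepsilon$. Elsewhere that solution equals $U^{\rm in}$ or $U^{\rm out}$. Thus $u$ stays small and $\nabla_{t,x}u$ stays bounded. The usual continuation criterion then extends the smooth solution past $T_\varepsilon$, a contradiction.

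Hence $R>0$ on a set of positive measure in this rectangle, and the last assertion of Proposition 3.5 proves (ii). ∎

## Appendix. Some useful lemmas

**Lemma A.1** ([16] and [3, Chapters 7 and 10] for $\beta=0$; [12] and [2] in general). *Let $W_t+F(W)_x=\beta(x)g(W)$ be strictly hyperbolic near $W=0$, with $F,g$ smooth and $\beta\in C_0^\infty$. Suppose that each characteristic field is genuinely nonlinear or linearly degenerate. Given a neighborhood of $0$, there are $\varepsilon_1,h_1>0$, with $h_1=\infty$ if $\beta=0$, such that the following holds.*

*Each datum with $\|W_0\|_{L^\infty}+\operatorname{TV}(W_0)\le\varepsilon_1$ has a weak solution $W\in BV_{\rm loc}\cap C([0,h_1);L^1_{\rm loc})$ with values in that neighborhood. Its jumps are Lax shocks or contact discontinuities. For $t>0$, it is continuous outside a countable set and countably many Lipschitz curves $x=x_i(t)$.*

**Lemma A.2** ([10], [15]). *Let $U$ be an entropy solution and $\hat U$ a bounded, locally Lipschitz solution of (1.3). Put*
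$$\mathcal H=\tfrac12|v-\hat v|^2+Q(u)-Q(\hat u)-P(\hat u)(u-\hat u).$$
*Then*
$$\partial_t\mathcal H+\operatorname{div}\big((P(u)-P(\hat u))(v-\hat v)\big)\le\hat u_t\,\big(P(u)-P(\hat u)-P'(\hat u)(u-\hat u)\big).$$
*If $\hat u_t$ is bounded above, the two solutions agree in a backward cone of sufficiently large speed whenever they have the same $L^1$ trace on its base. Speed $2$ suffices when both solutions are small.*

The assertion about cones follows from Gronwall's inequality, because the bracket on the right lies between $0$ and $C\mathcal H$.

**Lemma A.3** ([20, (2.15), Lemma 3.1 and Lemma A.1]). *For the data of Theorem 1.2, $b<\tau_0$ and small $\varepsilon$, the smooth solution satisfies*
$$|\partial_{t,r}^{\,i}u|\le C_b(1+t)^{-1/2}\Big(\varepsilon(1+|t-r|)^{-1/2-i}+\varepsilon^{3/2}(1+|t-r|)^{1/2-i}\Big)$$
*for $1\le i\le3$ and $\varepsilon\sqrt{1+t}\le b$. If $u_0,u_1$ are supported in $r\le M$, then $u=0$ for $r\ge t+M$.*

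**Lemma A.4.** *Let $f$ be continuous and periodic with period cell $\Sigma$. Then*
$$\int_a^bf(Nt,Nx)\,dx\to(b-a)\int_\Sigma f\qquad(N\to\infty),$$
*uniformly in $t$ and for $a,b$ in bounded sets.*

**Proof.** The sides of $\Sigma$ have irrational slope, so every nonzero vector of the dual lattice has nonzero $x$-component. The claim therefore holds for trigonometric polynomials, and these are uniformly dense. ∎

## References

1. L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
2. F. Ancona, L. Caravenna, A. Marson, On the structure of BV entropy solutions for hyperbolic systems of balance laws with general flux function, *J. Hyperbolic Differ. Equ.* 16 (2019).
3. A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford, 2000.
4. A. Bressan, C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, *Arch. Ration. Mech. Anal.* 247 (2023).
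5. A. Bressan, Y. Zheng, Conservative solutions to a nonlinear variational wave equation, *Comm. Math. Phys.* 266 (2006).
6. G. Chen, S. G. Krupa, A. F. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, *Arch. Ration. Mech. Anal.* 246 (2022).
7. R. M. Chen, A. F. Vasseur, C. Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, preprint, 2024.
8. E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, *Comm. Pure Appl. Math.* 68 (2015).
9. E. Chiodaroli, O. Kreml, V. Mácha, S. Schwarzacher, Non-uniqueness of admissible weak solutions to the compressible Euler equations with smooth initial data, *Trans. Amer. Math. Soc.* 374 (2021).
10. C. M. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979).
11. C. M. Dafermos, Continuous solutions for balance laws, *Ric. Mat.* 55 (2006).
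12. C. M. Dafermos, L. Hsiao, Hyperbolic systems of balance laws with inhomogeneity and dissipation, *Indiana Univ. Math. J.* 31 (1982).
13. C. De Lellis, L. Székelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).
14. B. Ding, I. Witt, H. Yin, On the lifespan of and the blowup mechanism for smooth solutions to a class of 2-D nonlinear wave equations with small initial data, arXiv:1210.7980.
15. R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, *Indiana Univ. Math. J.* 28 (1979).
16. J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, *Comm. Pure Appl. Math.* 18 (1965).
17. C. J. P. Johansson, R. Tione, $T_5$ configurations and hyperbolic systems, *Commun. Contemp. Math.* 26 (2024).
18. B. Kirchheim, S. Müller, V. Šverák, Studying nonlinear PDE by geometry in matrix space, in *Geometric Analysis and Nonlinear Partial Differential Equations*, Springer, 2003.
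19. C. Klingenberg, S. Markfelder, The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock, *Arch. Ration. Mech. Anal.* 227 (2018).
20. J. Li, I. Witt, H. Yin, On the blowup and lifespan of smooth solutions to a class of 2-D nonlinear wave equations with small initial data, arXiv:1110.0662.
21. A. Lorent, G. Peng, On the rank-1 convex hull of a set arising from a hyperbolic system of Lagrangian elasticity, *Calc. Var. Partial Differential Equations* 59 (2020).
22. S. Müller, V. Šverák, Convex integration for Lipschitz mappings and counterexamples to regularity, *Ann. of Math.* 157 (2003).
23. B. Perthame, A. E. Tzavaras, Kinetic formulation for systems of two conservation laws and elastodynamics, *Arch. Ration. Mech. Anal.* 155 (2000).
24. H. Yin, Formation and construction of a shock wave for 3-D compressible Euler equations with the spherical initial data, *Nagoya Math. J.* 175 (2004).
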